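# Sorting with Priced Information: A Square-Root Upper Bound and a Polynomial Lower Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We must sort $n$ elements when every comparison has its own known price, and we compete with the cheapest proof of the sorted order. For arbitrary prices, the best known bounds on the competitive ratio were $O(n)$ and $\Omega(\log n)$. We give a randomized $O(\sqrt n\log^4 n)$-competitive algorithm, which settles whether a sublinear ratio is possible. We also prove that every randomized algorithm has ratio $\Omega(n^{1/3}/\log n)$, which rules out a polylogarithmic ratio. The algorithm builds on the random certificates that Lu, Ren, Sun and Zhang introduced for sorting with predictions.

## 1. Introduction

A set $V$ of $n\ge2$ elements has a hidden order $v_1\prec\dots\prec v_n$. Comparing $u$ with $v$ costs a known amount $c(u,v)=c(v,u)\in[0,\infty]$. The cheapest proof of the order costs
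$$\mathrm{OPT}=\sum_{i<n}c(v_i,v_{i+1}),$$
which we assume is finite. A randomized algorithm is *$\rho$-competitive* if, for every cost function and every fixed hidden order, it always outputs the order and has expected cost at most $\rho\cdot\mathrm{OPT}$. The problem was posed by Charikar et al. [3].

### Previous results

- **Arbitrary costs.** The best known ratio is $O(n)$, due to Gupta and Kumar [7] (see the account in [9]). The best known lower bound is the $\Omega(\log n)$ of ordinary sorting. The often quoted $\Omega(n)$ bound concerns finding the maximum and does not transfer to sorting [5, 9]. Goswami and Jacob [5] ask whether arbitrary costs force ratio $\Omega(n)$ or admit ratio $o(n)$.
- **Few distinct costs.** Jiang, Wang, Zhang and Zhang [9] obtain $\tilde O(n^{1-1/(2W)})$ for $W$ distinct costs. Goswami and Jacob obtain $\tilde O(n^{3/4})$ for costs in $\{0,1,n,\infty\}$ [5], and $O(\log^3n)$ for bichromatic costs [6].
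- **Costs in $\{1,\infty\}$.** This is generalized sorting. After the bounds of [8, 11, 1], Khanna, Putterman and Song [10] reached ratio $O(\log^4 n)$. Daliri and Mackey [4] then reached the optimal $O(\log n)$.

### New results

**Theorem 1.** For arbitrary costs there is a randomized $O(\sqrt n\log^4n)$-competitive sorting algorithm. Its expected running time is polynomial in the input length.

This answers the question of [5]. It also improves the bound of [9] for every $W\ge2$.

**Theorem 2.** Every randomized algorithm has competitive ratio $\Omega(n^{1/3}/\log n)$. For each fixed $d\ge2$, the ratio is $\Omega(n^{(1-1/d)/3})$ even with only $d+1$ distinct positive finite costs.

So the recent optimal bound for generalized sorting cannot extend to arbitrary prices. We do not determine the exact exponent, which lies between $1/3$ and $1/2$.

### Ideas and credit

Lu, Ren, Sun and Zhang [12] sort with unit costs, given a prediction of every allowed comparison. They postpone a vertex while two of its verified in-neighbours are not yet known to be comparable. This certificate is chosen at random, and certificates expire in an order independent of that choice. Hence only $O(\log n)$ certificates are needed per vertex.

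We use these certificates as *locks* that remove false candidates from a tree of possible prefixes of the order. No predictions are given, so we buy them in batches of $\sqrt n$ vertices. The tree then has $\tilde O(\sqrt n)$ leaves, and each link of the true order can be found for $\tilde O(\sqrt n)$ times its own price.

Our batch predictor adapts the landmark method of [10], Mumey [13] and [4], as presented in [4]. Its analysis uses the Occam's razor argument of [2]. We prove everything we need from these works.

## 2. The algorithm

### 2.1 Predictions for a batch

**Lemma 3.** Let $Z\subseteq V$, and let $N_z\subseteq V\setminus\{z\}$ be given for each $z\in Z$. A polynomial-time randomized procedure makes $O(n\log^3n)$ comparisons, all of the form $(z,u)$ with $u\in N_z$, and outputs sets $A_z\subseteq N_z$. The expected number of $z\in Z$ with
$$A_z\ne\{u\in N_z:u\prec z\}$$
is at most $|Z|/100$.

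*Proof.* Start with lists $L_z=N_z$ and with $A_z=\emptyset$. Run one stage for each value $D=n(3/4)^i\ge1$, where $i=0,1,\dots$. There are $J=O(\log n)$ stages. Put $\eta=1/(500J)$.

At the start of a stage all lists have length at most $D$. The following definitions refer to the lists at that moment. Let $U_z=\{u\in L_z:z\prec u\}$. Call $z$ *long* if $|L_z|>3D/4$. A long $z$ is *low* if $|U_z|\ge\frac38|L_z|$, and *high* if $|L_z\setminus U_z|\ge\frac38|L_z|$.

A sequence $h=(a_1,a_2,\dots)$ of elements of $Z$ ranks each $u\in V$ by the least $i$ with $u\in U_{a_i}$. The rank is $\infty$ if there is no such $i$, and ties are broken by a fixed rule. Let $R_h(z)$ be the first $\lceil|L_z|/4\rceil$ elements of $L_z$ in this ranking. Call $h$ *safe for $z$* if $R_h(z)\subseteq U_z$.

Put $r=\lfloor11n/D\rfloor$. Sample
$$Y=\left\lceil\frac{r\ln(n+1)+\ln(1/\eta)}{\eta}\right\rceil$$
elements of $Z$ independently and uniformly, and compare each with its entire list. This takes at most $YD=O(n\log^2n)$ comparisons.

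*Finding a short sequence.* Take any linear order $\lhd$ consistent with these answers. Scan the distinct sampled low elements in decreasing $\lhd$-order, starting with $h$ empty. Call $u$ *covered* if $u\in U_a$ for some $a$ already in $h$. Append the current element $z$ to $h$ if fewer than $|L_z|/4$ elements of $L_z$ are covered.

Each appended element covers more than $|L_z|/8>3D/32$ new elements. So $h$ has length at most $r$.

Suppose $u\in L_z$ is already covered, by $a$, when $z$ is scanned. Then $z\lhd a\lhd u$. Since $z$ and $u$ were compared, $u\in U_z$. Thus, just after $z$ is scanned, at least a quarter of $L_z$ is covered and all these elements lie in $U_z$. They precede the rest of $L_z$ in the final ranking. So $h$ is safe for every sampled low element.

*Generalization.* There are at most $(n+1)^r$ sequences of length at most $r$, and their safety does not depend on the sample. A fixed sequence that is unsafe for more than $\eta|Z|$ low elements is safe for all sampled low elements with probability at most $e^{-\eta Y}$. By a union bound, our $h$ is such a sequence with probability at most $\eta$. So $h$ is unsafe for at most $2\eta|Z|$ low elements in expectation.

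By symmetry, we also compute sets $R'(z)\subseteq L_z$ of size $\lceil|L_z|/4\rceil$ that lie entirely below $z$, for all but an expected $2\eta|Z|$ high elements.

*Shrinking the lists.* Compare each long $z$ with $O(\log(1/\eta))$ random elements of $L_z$. If at least half are above $z$, delete $R_h(z)$ from $L_z$. Otherwise move $R'(z)$ from $L_z$ to $A_z$. By Hoeffding's inequality, with probability at least $1-\eta$ we take the first action only if $z$ is low and the second only if $z$ is high.

All lists now have length at most $3D/4$, and in expectation at most $5\eta|Z|$ of them had an element misclassified. After the last stage all lists are empty. Summing over the $J$ stages proves the lemma. ∎

### 2.2 The tree and the locks

The algorithm runs independent *trials*, each with a guess $B>0$ for OPT. Fix a trial, and put $\delta=B/n$ and $b=\lceil\sqrt n\rceil$.

Add an artificial minimum $v_0$. We maintain a growing digraph $K$ of true relations, which initially consists of the arcs $v_0\to v$. **A comparison adds an arc to $K$ only where we say so.** Two vertices are *$K$-comparable* if one reaches the other in $K$. Call $v_i$ *resolved* if $v_{i-1}\to v_i$ is in $K$. Thus $v_1$ is resolved from the start. The algorithm does not know which vertices are resolved.

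Some vertices are *locked*, as described below. Let $\mathrm{Down}(v)$ be the set of vertices that reach $v$ in $K$, including $v$. Let $T$ consist of the vertices $v$ for which $\mathrm{Down}(v)$ is a chain of $K$ with no locked vertex.

The set $T$ is a tree rooted at $v_0$, in which the parent of $v$ is the largest other element of $\mathrm{Down}(v)$. A resolved $v_i\in T$ has parent $v_{i-1}$. Hence:

> Of any two siblings in $T$, at least one is unresolved. (1)

A *lock* on $z$ consists of a set $A\subseteq V\setminus\{z\}$ and a fresh uniformly random order of the unordered pairs from $A$. We *inspect* the lock as follows.

- If $A$ contains a $K$-incomparable pair, the first such pair is the *certificate*. If the certificate is new, compare $z$ with both its members. If either is above $z$, remove the lock. No arcs are added.
- Otherwise remove the lock. If $A\neq\emptyset$, compare $z$ with the largest element $u$ of the chain $A$, and add $u\to z$ to $K$ if $u\prec z$.

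The procedure **Settle** inspects all locks in a fixed vertex order, and repeats until a full pass removes no lock. Other parts of the algorithm see the locks only through $K$ and the set of locked vertices.

**Lemma 4.**

(a) Conditioned on the history before its creation, a lock makes $O(\log n)$ comparisons in expectation.

(b) If $A$ lies entirely below $z=v_i$ and contains $v_{i-1}$, then $z$ is resolved once the lock is removed.

(c) After Settle, if $m<n$ and $v_1,\dots,v_m$ are resolved, then $v_1,\dots,v_{m+1}\in T$.

*Proof.* (a) This is the argument of [12]. Fix all random choices except this lock's order of pairs. Consider a modified trial in which this lock makes no certificate comparisons, and so stays until an inspection finds that $A$ is a chain.

The modified trial does not use the order of pairs. It gives each pair an expiry time, namely the time at which it becomes $K$-comparable, or $\infty$ if it never does. The real trial agrees with the modified one until the real lock is removed.

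A certificate must therefore expire strictly later than every pair before it in the random order. The $i$-th pair has this property with probability at most $1/i$. So there are at most $\sum_{i\le n^2}1/i=O(\log n)$ certificates in expectation.

(b) The lock can be removed only in the second case, and then $u=v_{i-1}$.

(c) After Settle, every locked vertex has two $K$-incomparable vertices truly below it. Every vertex below one of $v_1,\dots,v_{m+1}$ lies in the $K$-chain $v_0,\dots,v_m$. So none of these vertices is locked, and their sets $\mathrm{Down}$ are chains. ∎

### 2.3 Keeping the tree narrow

Each vertex has a count of *tickets*, initially zero. There are queues $Q_0,Q_1,\dots$, initially empty. Counts and queues persist throughout the trial.

**Prune.** While $T$ has two siblings, neither of which is in a queue, do the following.

1. Give each of the two a ticket. If more than $100n$ tickets have now been issued, abort the trial.
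2. If either count has become a power of two, say $2^\ell$, put that vertex in $Q_\ell$.
3. While some $Q_\ell$ has at least $b$ vertices, remove a set $Z$ of $b$ of them. Apply Lemma 3 with
$$N_z=\{u\ne z:c(u,z)\le2^\ell\delta\}.$$
Lock each $z\in Z$ with the set $A_z$, and call Settle.

In step 3 we say that $z$ is *processed at level $\ell$*. Only unlocked, unqueued vertices receive tickets, so no vertex ever has two locks.

**Lemma 5.**

(a) When Prune returns, $T$ has $O(b\log n)$ leaves.

(b) The batches and locks of a trial have total expected cost $O(B\sqrt n\log^3n)$.

(c) If $B\ge\mathrm{OPT}$, the trial aborts with probability at most $1/10$.

*Proof.* (a) Every vertex has at most one unqueued child. So the number of leaves is at most one more than the number of queued vertices. There are $O(\log n)$ nonempty queues, each with fewer than $b$ vertices.

(b) Let $S\le100n+2$ be the number of tickets issued. A vertex is processed at most once at each level $\ell$, and only after it has received $2^\ell$ tickets. Hence
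$$\sum_{(z,\ell)\text{ processed}}2^\ell\le2S.\tag{2}$$
A batch at level $\ell$ contributes $b2^\ell$ to this sum and costs $O(n\log^3n)\,2^\ell\delta$. So all batches together cost $O(B(n/b)\log^3n)$. By Lemma 4(a) and (2), the locks cost $O(B\log n)$ in expectation.

(c) Let $t_z$ count the tickets that $z$ receives while unresolved. These are its first $t_z$ tickets, and (1) gives $S\le2\sum_zt_z$.

Let $M$ be the sum of $2^\ell$ over the processed pairs $(z,\ell)$ for which Lemma 3 returned an incorrect set. Applying that lemma to each batch conditionally on the past, and using (2), gives $\mathbb EM\le\mathbb ES/50$.

Suppose $z=v_i$ has $t_z\ge2$, and choose $\ell$ with $2^\ell<t_z\le2^{\ell+1}$. Between its tickets numbered $2^\ell$ and $2^\ell+1$, the vertex $z$ was processed at level $\ell$, locked and unlocked, yet it stayed unresolved. By Lemma 4(b), either its set $A_z$ was incorrect or $c(v_{i-1},v_i)>2^\ell\delta$. Therefore
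$$\sum_zt_z\le n+2\,\mathrm{OPT}/\delta+2M\le3n+2M.$$
It follows that $\mathbb ES\le6n+\frac4{50}\mathbb ES$, so $\mathbb ES<7n$. Markov's inequality finishes the proof. ∎

### 2.4 Extending the true prefix

**Lemma 6.** Suppose the locks are settled and $T$ has $\lambda$ leaves. A deterministic procedure **Advance**$(\theta)$ makes $O(\lambda\log^2n)$ comparisons, each of cost at most $\theta$, and adds only true arcs to $K$. If $v_{m+1}$ is the first unresolved vertex and $c(v_m,v_{m+1})\le\theta$, the procedure resolves $v_{m+1}$.

*Proof.* Freeze $T$ during the procedure. Split it into $\lambda$ downward paths by joining each non-leaf to a child with a largest subtree [14]. Subtree size at least halves on leaving such a path. So every path from the root meets at most $H=1+\log_2(n+1)$ of them.

A *head* is a vertex that has a sibling. There are at most $2\lambda$ heads. For a head $z$ and a path $P$, let $P_z$ list, in increasing order, the vertices $x\in P$ that are incomparable with $z$ in $T$ and satisfy $c(x,z)\le\theta$. If $P_z$ is nonempty, the pair $(z,P)$ starts *live*, and its *entry* is the first element of $P_z$.

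While some path $P$ has live pairs, choose one, $(z,P)$, whose entry $x$ has median depth among them. Compare $x$ with $z$.

1. If $z\prec x$, kill all live pairs of $P$ whose entry is $x$ or deeper.
2. If $x\prec z$, use binary search in $P_z$ to find its last element $x'\prec z$. Add $x'\to z$ to $K$ and kill $(z,P)$. If this case has now occurred more than $H$ times for $z$, kill all pairs of $z$.

Case 1 kills at least half the live pairs of $P$, so it occurs $O(\log n)$ times per path. Case 2 occurs $O(\log n)$ times per head. This gives the bound on comparisons.

Now let $z=v_{m+1}$. By Lemma 4(c), $v_0,\dots,v_m$ is a path of $T$ from the root, and $z\in T$. Since $z$ is unresolved, its parent is some $v_j$ with $j<m$. So $z$ is a head and is incomparable with $v_m$ in $T$. Let $P$ contain $v_m$. Then $v_m\in P_z$, and the entry of $(z,P)$ lies in the prefix $\{v_0,\dots,v_m\}$.

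Case 1 cannot kill $(z,P)$. That would require a comparison giving $z'\prec x$, where $x$ is in the prefix and $z'$ is incomparable with $x$ in $T$. But such a $z'$ is outside the prefix, so $x\prec z'$.

Case 2 occurs for $z$ only on paths that meet the prefix, hence at most $H$ times. So $(z,P)$ stays live until it is itself chosen. Its binary search then finds $v_m$. ∎

### 2.5 Proof of Theorem 1

Let $p(i)$ be the largest power of two dividing $i$. A trial is:

> For $i=1,\dots,3n$, call Prune, then Advance$(p(i)\delta)$, then Settle.

The trial succeeds if $K$ ends with a directed Hamiltonian path. Such a path is necessarily the true order.

We have $\sum_{i\le3n}p(i)=O(n\log n)$. By Lemmas 5(a) and 6, the calls to Advance cost
$$O(b\log^3n)\cdot O(n\log n)\cdot\delta=O(B\sqrt n\log^4n).$$
By Lemma 5(b), the same bound holds for the expected cost of the whole trial, for every $B$.

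Suppose $B\ge\mathrm{OPT}$ and the trial does not abort. Let $v_{m+1}$ be the first unresolved vertex. Let $p$ be the least power of two with $p\ge\max\{1,c(v_m,v_{m+1})/\delta\}$. One of the next $p$ iterations has $p(i)\ge p$, so $v_{m+1}$ is resolved within
$$p\le1+2c(v_m,v_{m+1})/\delta$$
iterations. These bounds sum to at most $n+2\,\mathrm{OPT}/\delta\le3n$. By Lemma 5(c), a trial with $B\ge\mathrm{OPT}$ therefore succeeds with probability at least $9/10$.

The full algorithm first makes all free comparisons. If these determine the order, it stops. Otherwise $\mathrm{OPT}\ge c_{\min}$, the least positive cost. It then runs trials with $B=c_{\min},2c_{\min},4c_{\min},\dots$ until one succeeds. The expected sum of the guesses is at most
$$2\,\mathrm{OPT}+2\,\mathrm{OPT}\sum_{j\ge0}(2/10)^j=O(\mathrm{OPT}).$$
Each trial takes polynomial time, and the expected number of trials is $O(1+\log(\mathrm{OPT}/c_{\min}))$. ∎

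## 3. The lower bound

**Proposition 7.** Let $X\ge2$ and $d\ge1$ be integers, with $q=X^d$ larger than a suitable absolute constant. There are costs in $\{0,X^{-d},\dots,X^{-1},1,\infty\}$ on $O(q^3)$ elements, and a distribution on orders, such that:

- every order in the support has $\mathrm{OPT}=O(dXq)$;
- every algorithm that finds the order with probability at least $2/3$ has expected cost $\Omega(q^2)$.

The competitive ratio is therefore $\Omega(q/(dX))$. Taking $X=2$ gives the first part of Theorem 2, and fixing $d$ gives the second. Other values of $n$ are reached by appending elements whose comparisons are all free.

The construction hides its secrets in a cycle. Each node of a tree has a secret permutation, and each parent hides the permutations of its children. The leaves in turn hide the permutation of the root.

### 3.1 The orders

Take a complete $X$-ary tree of depth $d$, and number its leaves $1,\dots,q$. Write $h(g)$ for the depth of a node $g$, and $o$ for the root. Each node has an independent uniformly random permutation $\pi_g$ of $[q]$. Put $R_g=X+1$ for internal nodes and $R_g=1$ for leaves.

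**Carriers.** An internal node $g$ has *carriers* $(g,1),\dots,(g,q)$. A leaf $\ell$ has only the carriers $(\ell,1),\dots,(\ell,q-1)$. We call $(\ell,q)$ its *phantom*, and write $s_\ell=\pi_\ell(q)$.

A carrier $(g,i)$ is a chain of elements with positions $0,1,\dots,(R_g+1)q$. Its *key* $k=\pi_g(i)$ cuts it into the following nonempty intervals:

- the *prefix* $[0,\,k-1]$;
- for each $r=1,\dots,R_g$, *piece $r$*, which is $[(r-1)q+k,\ rq+k-1]$;
- the *suffix* $[R_gq+k,\ (R_g+1)q]$.

The prefix ends among the first $q$ positions, and the suffix starts among the last $q$.

**Decoys.** Each leaf $\ell$ has further elements $x_{\ell,j}$ and $y_{\ell,j}$ for $j\in[q]$.

**Slots.** Node $g$ has $R_g$ *rounds*. Round $r$ consists of the slots $(g,r,1),\dots,(g,r,q)$, in this order. The *timeline* of a leaf is its single round. The timeline of an internal node is

> round 1, timeline of child 1, round 2, …, timeline of child $X$, round $X+1$.

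The full sequence consists of $q$ *opening slots*, the timeline of the root, and $q$ *closing slots*. It does not depend on the permutations. Put one new *clock* element between every two consecutive slots, and one at each end.

The hidden order is obtained by filling the slots as follows.

| Slot | Contents, in order |
|---|---|
| opening slot $\ell$ | prefix of $(o,\ell)$; $x_{\ell,s_\ell}$ |
| $(g,r,j)$, $g$ internal | prefix of carrier $j$ of child $r$; piece $r$ of the carrier of $g$ with key $j$; suffix of carrier $j$ of child $r-1$ |
| $(\ell,1,j)$, $j\ne s_\ell$ | $y_{\ell,j}$; piece 1 of the carrier of $\ell$ with key $j$; $x_{\ell,j}$ |
| $(\ell,1,s_\ell)$ | empty |
| closing slot $\ell$ | $y_{\ell,s_\ell}$; suffix of $(o,\ell)$ |

In the second row, a prefix or suffix is omitted if the child or its carrier does not exist.

Every element appears exactly once, and the positions of each carrier appear in increasing order. There are $O(q/X)$ internal nodes with $O(Xq^2)$ elements each, and $q$ leaves with $O(q^2)$ elements each. The total is $O(q^3)$.

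### 3.2 The costs

For a slot $\sigma$, let $\sigma^-$ and $\sigma^+$ be the clock elements just before and just after it. For $\sigma=(g,r,j)$ define two sets.

- If $g$ is a leaf, let $\mathrm{In}(\sigma)=\{y_{g,j}\}$ and $\mathrm{Out}(\sigma)=\{x_{g,j}\}$.
- If $g$ is internal, let $\mathrm{In}(\sigma)$ be the first $q$ positions of carrier $j$ of child $r$, or $\{\sigma^-\}$ if that carrier does not exist. Let $\mathrm{Out}(\sigma)$ be the last $q$ positions of carrier $j$ of child $r-1$, or $\{\sigma^+\}$ if that carrier does not exist.

For all choices of the permutations,
$$\sigma^-\preceq e\quad\text{for }e\in\mathrm{In}(\sigma),\qquad f\preceq\sigma^+\quad\text{for }f\in\mathrm{Out}(\sigma).\tag{3}$$

Each pair of elements gets its cost from the first rule that applies.

1. A pair whose order is the same for all choices of the permutations costs $0$.
2. For each slot $\sigma=(g,r,j)$ and each carrier $(g,i)$, the following pairs cost $X^{-h(g)}$:
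   - the carrier's position $(r-1)q+j$ with any element of $\mathrm{In}(\sigma)$;
   - its position $rq+j-1$ with any element of $\mathrm{Out}(\sigma)$.
3. For all $\ell,j\in[q]$, the following pairs cost $1$:
   - $x_{\ell,j}$ with any of the first $q$ positions of $(o,\ell)$, or with the clock element after opening slot $\ell$;
   - $y_{\ell,j}$ with any of the last $q$ positions of $(o,\ell)$, or with the clock element before closing slot $\ell$.
4. Every other pair costs $\infty$.

These costs do not depend on the permutations.

To bound OPT, consider the consecutive pairs from $\sigma^-$ to $\sigma^+$. Pairs inside one carrier are free, and so are pairs of clock elements. The first position of a carrier, its last position, and a decoy in its leaf slot each form a free pair with the adjacent clock element.

At most two pairs remain in each slot. They fall under rule 2 in a slot of a node, and under rule 3 in an opening or closing slot. Hence
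$$\mathrm{OPT}\le4q+\sum_{h=0}^dX^h\cdot2(X+1)q\cdot X^{-h}=O(dXq).$$

### 3.3 Reduction to a guessing game

A *test* $(g,i,j)$ asks whether $\pi_g(i)=j$. We say that it is at node $g$, in row $i$ and column $j$. It costs $1$ if $(g,i)$ is a phantom, and $X^{-h(g)}$ otherwise.

A test may *reveal* entries of $\pi_g$ *directly*, in two ways.

- A positive test reveals its entry.
- The $\lceil q/8\rceil$-th test in a row of $\pi_g$ reveals that row's true entry, and likewise for a column. We say that the test *saturates* the row or column.

After each test, the following rules are applied until nothing changes.

- If $\pi_g(i)=j$ is revealed, reveal the key of carrier $j$ in each child of $g$ that has such a carrier.
- If $s_\ell$ is revealed, reveal $\pi_o(\ell)$.

In particular, phantom entries are only ever revealed directly.

**Lemma 8.** Every comparison of finite cost can be simulated by at most one test of the same cost.

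*Proof.* Comparisons under rule 1 need no test.

For rule 2, test $(g,i,j)$. Suppose the key $k=\pi_g(i)$ differs from $j$. Position $(r-1)q+j$ lies in piece $r$ if $k<j$, and in the preceding piece or the prefix if $k>j$. In both cases it precedes $\sigma^-$. Similarly, position $rq+j-1$ lies in piece $r$ if $k>j$, and in the following piece or the suffix if $k<j$. In both cases it follows $\sigma^+$. So (3) determines the answer.

If $k=j$, the two positions are the ends of the piece in $\sigma$. Their order relative to a clock element or a decoy is given by the table, since $j\ne s_g$ when $g$ is a leaf. Their order relative to carrier $j$ of a child is determined by that carrier's key, which has been revealed.

For rule 3, test $(\ell,q,j)$. If $j\ne s_\ell$, both decoys lie in the timeline of leaf $\ell$. The first $q$ positions of a root carrier occur by the end of the root's first round. Its last $q$ positions occur no earlier than the root's last round. Every leaf timeline lies between these two rounds, so the answer is determined. If $j=s_\ell$, the answer is determined by the revealed key $\pi_o(\ell)$. ∎

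### 3.4 The game is expensive

**Lemma 9.** A strategy that always spends at most $\Gamma$ reveals at least $q/4$ entries of $\pi_o$ with probability at most $576\,\Gamma/q^2$.

*Proof.* By averaging, we may assume that the strategy is deterministic. Let $m_g$ be the current number of revealed entries of $\pi_g$. Call a test at $g$ *fresh* if $m_g<q/2$ just before it.

**Step 1: entries are hard to guess.** Suppose $m_g<q/2$ and row $i$ of $\pi_g$ is unrevealed. We claim that for every $j$,
$$\Pr[\pi_g(i)=j\mid\text{history}]\le4/q.\tag{4}$$

The history is a conjunction of conditions, each on one entry of one permutation. So the unrevealed part of $\pi_g$ is a uniformly random bijection between $m>q/2$ rows and $m$ columns that avoids the negatively tested cells. Each of these rows and columns has fewer than $q/8$ such cells.

Take an allowed bijection $\pi$ with $\pi(i)=j$. For at least $m-1-q/4$ other rows $i'$, swapping the values at $i$ and $i'$ gives an allowed bijection. The result does not map $i$ to $j$, and it determines both $\pi$ and $i'$. So the probability in (4) is at most $1/(m-q/4)\le4/q$.

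**Step 2: few entries are revealed directly.** Let $N_g$ be the number of tests at $g$. Let $D_g$ be the number of entries newly revealed directly by fresh tests at $g$, and put
$$\Phi=\sum_gX^{-h(g)}D_g.$$
By (4), positive fresh tests contribute at most $4\,\mathbb EN_g/q$ to $\mathbb ED_g$. Saturations contribute at most $16\,\mathbb EN_g/q$. Since $\sum_gX^{-h(g)}N_g\le\Gamma$,
$$\mathbb E\Phi\le20\,\Gamma/q.\tag{5}$$

Let $F$ be the number of phantom entries revealed by fresh tests. There are at most $\Gamma$ tests in phantom rows. Their positive answers contribute at most $4\Gamma/q$ to $\mathbb EF$, and saturations of these rows contribute at most $8\Gamma/q$.

There are at most $q\Gamma$ tests at leaves, so at most $8\Gamma$ of them saturate a column. Whether a test saturates its column is known before it is answered. If such a test is fresh, (4) shows that its column contains a previously unrevealed phantom entry with probability at most $4/q$. Altogether,
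$$\mathbb EF\le(4+8+32)\,\Gamma/q=44\,\Gamma/q.\tag{6}$$

**Step 3: revelations do not cascade.** If $g$ has parent $g'$, then between tests
$$\min\{m_g,q/2\}\le\min\{m_{g'},q/2\}+D_g.\tag{7}$$
Indeed, each revealed entry at $g'$ reveals at most one entry at $g$. So $m_g\le m_{g'}+D_g$ as long as all tests at $g$ have been fresh, and this implies (7). Just before the first non-fresh test at $g$, the left side of (7) is already $q/2$, and the right side never decreases.

Consider the first test after which $m_o\ge q/4$, if there is one. All tests at the root up to this point were fresh. So $m_o$ is at most $D_o$ plus the number of revealed phantom entries.

Suppose the phantom entry of leaf $\ell$ was revealed by a non-fresh test up to this point. Just before that test, $m_\ell\ge q/2$ and $m_o<q/4$. By (7), the values $D_g$ on the path from the root to $\ell$ sum to more than $q/4$.

A node $g$ lies on $qX^{-h(g)}$ root-to-leaf paths, so all the path sums add up to $q\Phi$. There are therefore at most $4\Phi$ such leaves, and
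$$q/4\le D_o+F+4\Phi\le5\Phi+F.$$
Both $\Phi$ and $F$ only increase afterwards. By (5), (6) and Markov's inequality, this event has probability at most $(144\,\Gamma/q)/(q/4)=576\,\Gamma/q^2$. ∎

*Proof of Proposition 7.* Let $\Gamma=q^2/1152$. Simulate a sorting algorithm using Lemma 8, and stop it before its cost would exceed $\Gamma-q$. If it outputs an order in the support, read off the claimed $\pi_o$ and test all its $q$ entries. This costs $q$ more.

If the algorithm is correct and spends at most $\Gamma-q$, then all of $\pi_o$ is revealed. By Lemma 9 this has probability at most $1/2$. So an algorithm that is correct with probability at least $2/3$ spends more than $\Gamma-q=\Omega(q^2)$ with probability at least $1/6$. ∎

The same proof works if $\infty$ is replaced by $q^2$. Thus the $\Omega(n^{1/3}/\log n)$ bound also holds when all costs are finite.

## References

1. S. Behnezhad and S. Ferrante. Generalized sorting via four-cycles. arXiv:2611.06745, 2026.
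2. A. Blumer, A. Ehrenfeucht, D. Haussler and M. Warmuth. Occam's razor. *Information Processing Letters* 24, 1987.
3. M. Charikar, R. Fagin, V. Guruswami, J. Kleinberg, P. Raghavan and A. Sahai. Query strategies for priced information. STOC 2000; *JCSS* 64, 2002.
4. M. Daliri and L. Mackey. Optimal generalized sorting. arXiv:2612.06291, 2026.
5. M. Goswami and R. Jacob. On instance-optimal algorithms for a generalization of nuts and bolts and generalized sorting. APPROX 2024; arXiv:2211.04601.
6. M. Goswami and R. Jacob. An algorithm for bichromatic sorting with polylog competitive ratio. arXiv:2311.05773.
7. A. Gupta and A. Kumar. Sorting and selection with structured costs. FOCS 2001.
8. Z. Huang, S. Kannan and S. Khanna. Algorithms for the generalized sorting problem. FOCS 2011.
9. S. H.-C. Jiang, W. Wang, Y. Zhang and Y. Zhang. Algorithms for the generalized poset sorting problem. ICALP 2024; arXiv:2304.01623.
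10. Khanna, Putterman and Song, 2026, as cited in [4].
11. W. Kuszmaul and S. Narayanan. Stochastic and worst-case generalized sorting revisited. FOCS 2021; arXiv:2111.07222.
12. P. Lu, X. Ren, E. Sun and Y. Zhang. Generalized sorting with predictions. SOSA 2021; arXiv:2011.00172.
13. Mumey, 2026, as cited in [4].
14. D. Sleator and R. Tarjan. A data structure for dynamic trees. *JCSS* 26, 1983.
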